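\documentclass{amsart}

\usepackage{amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title[Amenable groups isomorphic to their squares]{Finitely generated
amenable groups isomorphic to their direct squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a non-trivial finitely generated amenable group $G$ such that
$G\cong G\times G$, and show that every countable amenable group embeds into
a group of this kind. The proof uses an amenability criterion for groups
generated by continuous families of homeomorphisms of the Cantor set. The
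criterion weighs the capacity of the Schreier graphs against the number of
different graphs in the family.
\end{abstract}

\maketitle

\section{Introduction}

J.~M.~Tyrer Jones constructed in~\cite{jones} a non-trivial finitely
generated group isomorphic to its own direct square. A shorter construction
was given by D.~Meier~\cite{meier}, and G.~Baumslag and
C.~F.~Miller~\cite{baumslagmiller} found a non-trivial finitely presented
group that maps onto its square. Recently Meier's method was used
in~\cite[Theorem~5.3]{kazhdan} to produce an infinite group with property~(T)
isomorphic to its square.

Such groups tend to be large. For instance, Meier's group contains an amalgam
of two copies of the Baumslag--Solitar group $BS(2,3)$. As far as we know, it
has remained open whether a non-trivial finitely generated group
$G\cong G\times G$ can be \emph{amenable}.

The usual sources of amenable groups give no examples. A finitely generated
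group has only finitely many homomorphisms to a given finite group, so $G$
cannot have a non-trivial finite quotient. This excludes residually finite
groups, among them the Grigorchuk group~\cite{grigorchuk}, although that group
is commensurable with its square. It also excludes elementary amenable groups,
since their finitely generated simple quotients are finite~\cite{chou}. In
fact, $G$ has to map onto all finite powers of an infinite finitely generated
simple amenable group, and the first such simple groups were found only
in~\cite{juschenkomonod}.

We show that amenable examples exist, and that they are abundant.

\begin{theorem}
\label{th:main}
There exists a non-trivial finitely generated amenable group $G$ such that
$G\cong G\times G$.
\end{theorem}

\begin{theorem}
\label{th:embedding}
Every countable amenable group embeds into a finitely generated amenable group
isomorphic to its direct square. In particular, there are continuum many
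pairwise non-isomorphic groups as in Theorem~\ref{th:main}.
\end{theorem}

Our groups are generated by homeomorphisms of the Cantor set that depend on a
parameter, as in Grigorchuk's family $G_\omega$, and we let the group act for
all values of the parameter at once. The parameter space is a disjoint union
of two copies of itself, and restriction to either copy amounts to a change of
generators. This gives the isomorphism with the square. Meier's example
follows the same general pattern.

The difficulty is to make the group amenable. It is not enough to do so for
each value of the parameter, since a subdirect product of amenable groups can
be free. We use the method of K.~Juschenko, V.~Nekrashevych, and
M.~de~la~Salle~\cite{jns}, building on~\cite{juschenkomonod}, which deduces
amenability from recurrence of the Schreier graphs and amenability of the
groups of germs. Their theorem requires every generator to have finitely many
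singular points, whereas ours have a Cantor set of them. We prove a version
for families (Theorem~\ref{th:families}), in which the capacities of all the
different Schreier graphs are added up.

This leads to two competing requirements. The parameter contains a binary
sequence, and one change of generators has to move every bit of the sequence
to the place of its neighbor. On the other hand, the first $n$ bits give $2^n$
different graphs, so the remaining bits have to be separated from the singular
point by a resistance much greater than $2^n$. We reconcile the two by letting
a pair of generators act on large cycles by rotations whose angles obey a
hyperbolic linear recurrence. Successive changes of generators then spread a
bit over a cycle in a logarithmic number of steps. Yet at every moment
infinitely many of the cycles are rotated by very small angles, and so have
very large resistance.

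Section~\ref{s:prelim} collects three elementary lemmas, and
Section~\ref{s:families} contains the amenability criterion.
Theorem~\ref{th:main} is proved in Section~\ref{s:construction}, and
Theorem~\ref{th:embedding} in Section~\ref{s:embedding}. The proofs assume
only the standard properties of amenable groups.

\section{Amenable actions and random sets}
\label{s:prelim}

\subsection{Reiter's condition}

Let $\Gamma$ be a group with a finite symmetric generating set $S$. Recall
that $\Gamma$ is amenable if and only if for every $\epsilon>0$ there is a
finitely supported probability measure $\nu$ on $\Gamma$ such that
$\|s\nu-\nu\|_1<\epsilon$ for all $s\in S$. Amenability passes to subgroups,
quotients, extensions, and directed unions.

Suppose that $\Gamma$ acts on a set $\E$. For $\F\subset\E$ and $E\in\F$, the
\emph{loop group} of $\F$ at $E$ consists of the products $s_r\cdots s_1$ of
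elements of $S$ such that $s_r\cdots s_1E=E$ and $s_i\cdots s_1E\in\F$ for
all $i$.

\begin{lemma}
\label{lem:loops}
Suppose that for every $\epsilon>0$ there is a finitely supported probability
measure $\mu$ on $\E$ such that $\|s\mu-\mu\|_1<\epsilon$ for all $s\in S$,
and all loop groups of $\supp\mu$ are amenable. Then $\Gamma$ is amenable.
\end{lemma}

\begin{proof}
Make $\F=\supp\mu$ into a graph by joining $E$ to $sE$ whenever both belong to
$\F$. Choose a base point in each component, and denote by $E_*$ the base
point of the component of $E$. Let $\gamma_E\in\Gamma$ be the product of the
generators along a path from $E_*$ to $E$. If $E,sE\in\F$, then
$\gamma_{sE}^{-1}s\gamma_E$ belongs to the loop group at $E_*$. Choose a
finitely supported probability measure $\nu_{E_*}$ on this loop group that is
moved by less than $\epsilon$ by each of these finitely many elements. Then
$\nu=\sum_{E\in\F}\mu(E)\gamma_E\nu_{E_*}$ satisfies
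$\|s\nu-\nu\|_1\le\epsilon+\|s\mu-\mu\|_1<2\epsilon$.
\end{proof}

\begin{lemma}
\label{lem:product}
Let $(Q_i)$ be a collection of groups, each having an abelian subgroup of
index at most $d$. Then the Cartesian product $\prod_iQ_i$ is amenable.
\end{lemma}

\begin{proof}
A finitely generated subgroup of the product has finitely many subgroups of
index at most $d$. Their intersection has finite index, and it is abelian
because its image in every $Q_i$ is abelian.
\end{proof}

\subsection{Product measures}

Let $V$ be a set, and let $h\colon V\to[0,1]$ be finitely supported. Denote by
$\mu_h$ the law of the random finite subset of $V$ that contains each point
$x$ independently with probability $\sin^2(\pi h(x)/2)$. The next estimate
comes from~\cite[Section~2]{jns}.

\begin{lemma}
\label{lem:measures}
For all finitely supported $h,h'\colon V\to[0,1]$ we have
\[\|\mu_h-\mu_{h'}\|_1\le\pi\|h-h'\|_2.\]
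\end{lemma}

\begin{proof}
The unit vectors $\sqrt{\mu_h}$ and $\sqrt{\mu_{h'}}$ have scalar product
\[\prod_{x\in V}\cos\Bigl(\frac\pi2\bigl(h(x)-h'(x)\bigr)\Bigr)
\ge 1-\frac{\pi^2}8\|h-h'\|_2^2.\]
The distance between them is therefore at most $\frac\pi2\|h-h'\|_2$. By the
Cauchy--Schwarz inequality, $\|\mu_h-\mu_{h'}\|_1$ is at most twice this
distance.
\end{proof}

\section{Amenability of groups of families}
\label{s:families}

\subsection{Families of homeomorphisms}

Let $X_0,X_1,\ldots$ be finite sets, each with a distinguished letter $0$, and
let $X=\prod_{j\ge0}X_j$. Put $o=(0,0,\ldots)$, and let $V\subset X$ be the
set of sequences with finitely many non-zero letters. Let $\Par$ be a compact
totally disconnected metrizable space.

\begin{defi}
A \emph{family} is a homeomorphism $g$ of $X\times\Par$ of the form
$g(x,p)=(g_p(x),p)$. It is \emph{regular at $(x,p)$} if there are a beginning
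$w$ of $x$ and a word $w'$ of the same length such that $g_{p'}(wz)=w'z$ for
all continuations $z$ and all $p'$ in a neighborhood of $p$.

A family is \emph{finitary} if it is regular at every point. It is
\emph{directed} if it fixes $\{o\}\times\Par$ pointwise and is regular at all
other points.
\end{defi}

If $g$ is regular at a point and $g'$ is regular at its image, then $g'g$ is
regular at the point and $g^{-1}$ is regular at the image. Hence the finitary
families form a group, and so do the directed families. The group of finitary
families is locally finite: by compactness, finitely many of them lie in a
finite direct power of $\Sym(X_0\times\cdots\times X_n)$ for some $n$.

\subsection{An amenability criterion}

\begin{theorem}
\label{th:families}
Let $S_0$ and $S_1$ be finite symmetric sets of finitary and of directed
families, respectively, and let $\Gamma$ be the group generated by
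$S=S_0\cup S_1$. Assume the following.
\begin{enumerate}
\item The group $K=\langle S_1\rangle$ is amenable.
\item For every $\epsilon>0$ there are a partition of $\Par$ into clopen sets
$\Par_1,\ldots,\Par_m$, points $p_l\in\Par_l$, and finitely supported
functions $h_l\colon V\to[0,1]$ with $h_l(o)=1$, such that
\begin{equation}
\label{eq:constant}
s_p(x)=s_{p_l}(x)\quad\text{for all $s\in S$, $p\in\Par_l$, $x\in\supp h_l$,}
\end{equation}
and
\begin{equation}
\label{eq:energy}
\sum_{l=1}^m\sum_{s\in S}\sum_{x\in V}
\bigl|h_l(s_{p_l}(x))-h_l(x)\bigr|^2<\epsilon.
\end{equation}
\end{enumerate}
Then $\Gamma$ is amenable.
\end{theorem}

\begin{proof}
Let $\E$ be the collection of finite unions of sets $\{x\}\times C$, where
$x\in V$ and $C\subset\Par$ is clopen. For $s\in S$ and $x\in V$ the map
$p\mapsto s_p(x)$ is locally constant and takes values in $V$. Therefore
$\Gamma$ acts on $\E$. For $E\in\E$, let $H_E$ be the group of all
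$g\in\Gamma$ that preserve $E$ and are regular at every point of
$(X\times\Par)\setminus E$.

\begin{lemma}
\label{lem:HE}
The group $H_E$ is amenable.
\end{lemma}

\begin{proof}
For $x\in V$, let $\tau_x$ be the finitary family that exchanges the letters
$0$ and $x_j$ in the $j$th coordinate, for every $j$. It maps $(o,p)$ to
$(x,p)$, and $\tau_o=1$.

We claim that for every $g\in\Gamma$ and $(x,p)\in V\times\Par$, the family
$\tau_{g_p(x)}^{-1}g\tau_x$ coincides near $(o,p)$ with an element of $K$.
This property is preserved by products, so we may assume that $g\in S$. If $g$
is regular at $(x,p)$, then $\tau_{g_p(x)}^{-1}g\tau_x$ is regular at $(o,p)$
and fixes this point, hence is the identity near it. Otherwise $x=o$ and
$g\in S_1$, and the claim is clear.

Let $H\le H_E$ be finitely generated. It acts on $E$ through a finite group,
because the fibers of $E$ and the actions of the generators on them are
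constant on the pieces of a finite clopen partition of $\Par$. Passing to a
subgroup of finite index, we may assume that $H$ fixes $E$ pointwise.

By the claim and compactness, $E$ splits into finitely many sets
$\{x\}\times C$ such that, for each generator $g$ of $H$, the family
$\tau_x^{-1}g\tau_x$ coincides with an element of $K$ on a neighborhood of
$\{o\}\times C$. Each of these sets gives a homomorphism $H\to K/K_C$, where
$K_C$ is the normal subgroup of elements acting trivially near $\{o\}\times C$.
An element in the kernel of all these homomorphisms is regular on $E$ as well
as outside $E$, so it is finitary. Thus $H$ has a locally finite normal
subgroup with amenable quotient.
\end{proof}

Fix $\epsilon>0$, and take $\Par_l$, $p_l$, $h_l$ as in condition~(2). Put
$\widetilde V=V\times\{1,\ldots,m\}$ and $h(x,l)=h_l(x)$. Every $s\in S$
defines a permutation $\tilde s(x,l)=(s_{p_l}(x),l)$ of $\widetilde V$. For a
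finite set $F\subset\widetilde V$ put
\[E(F)=\bigcup_{(x,l)\in F}\{x\}\times\Par_l,\]
and let $\mu$ be the image of $\mu_h$ under the map $F\mapsto E(F)$.

By~\eqref{eq:constant}, we have $sE(F)=E(\tilde sF)$ for all
$F\subset\supp h$. So $s\mu$ is the image of $\mu_{h\circ\tilde s^{-1}}$, and
Lemma~\ref{lem:measures} together with~\eqref{eq:energy} gives
\[\|s\mu-\mu\|_1\le\pi\|h\circ\tilde s^{-1}-h\|_2<\pi\sqrt\epsilon.\]

Since $h_l(o)=1$, every set in $\supp\mu$ contains $\{o\}\times\Par$. Let
$s_r\cdots s_1$ be a product as in the definition of the loop group of
$\supp\mu$ at $E$. If a point lies outside $E$, then its image under
$s_i\cdots s_1$ lies outside $s_i\cdots s_1E$, hence outside
$\{o\}\times\Par$, and so $s_{i+1}$ is regular at that image. Consequently,
the loop group is contained in $H_E$. Lemmas~\ref{lem:HE}
and~\ref{lem:loops} finish the proof.
\end{proof}

\section{A group isomorphic to its square}
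\label{s:construction}

\subsection{The alphabets}

Fix $N=2^{120}$ (any sufficiently large integer would do). Define integers
$a_i$, $i\in\Z$, by
\[a_0=0,\qquad a_1=1,\qquad a_{i+1}=Na_i-a_{i-1}.\]

\begin{lemma}
\label{lem:sequence}
For every $n\ge1$ the following statements hold.
\begin{enumerate}
\item $a_{-n}=-a_n$ and $(N-1)^{n-1}\le a_n\le N^{n-1}$.
\item $a_{i+2n}\equiv a_i\pmod{a_n}$ for all $i\in\Z$.
\item Every residue modulo $a_n$ has the form $\sum_{i=1}^{n-1}l_ia_i$ with
$0\le l_i<N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The recurrence is symmetric under $i\mapsto-i$, so $a_{-i}=-a_i$. By induction,
$(N-1)a_i\le a_{i+1}\le Na_i$ for $i\ge1$. This gives (1), and (3) follows by
successive division with remainder by $a_{n-1},\ldots,a_1$. The sequences
$a_{n+i}$ and $-a_{n-i}$ satisfy the same recurrence and are congruent modulo
$a_n$ for $i=0,1$, hence for all $i$. Therefore $a_{2n+i}\equiv-a_{-i}=a_i$.
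\end{proof}

For $j\ge1$ put
\[n_j=2^{\lceil j/4\rceil+1},\qquad q_j=a_{n_j},\qquad X_j=\Z/q_j\Z,\qquad
R_j=\Z/4n_j\Z\times\Z/2n_j\Z.\]
The sequence $n_j$ is thus constant on blocks of four consecutive indices. For
$v\in X_j$, let $|v|$ be the least absolute value of an integer representing
$v$. We call the letter $v$ \emph{far} if $|v|\ge q_j/4$. Fix a far letter
$z_j\in X_j$.

Write $[5]=\{1,\ldots,5\}$ and $J_j=[5]\times R_j$, so that $|J_j|=40n_j^2$.
For $j\ge2$ we identify $J_j$ with a set of far letters of $X_{j-1}$. There
are enough of them by Lemma~\ref{lem:sequence}(1), as $n_j\le2n_{j-1}$.
Finally, let $X_0=U_1\sqcup\cdots\sqcup U_5$ consist of five copies of the set
$U_1=\{0\}\sqcup J_1$.

In the space $X=\prod_{j\ge0}X_j$ consider the clopen sets
\[W_j=\{x\in X\;:\;x_0=\cdots=x_{j-2}=0,\ x_{j-1}\in J_j\},\qquad j\ge1.\]
They are disjoint and converge to $o$. We identify $W_j$ with $[5]\times Y_j$,
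where
\[Y_j=R_j\times X_j\times X_{j+1}\times\cdots,\]
and write the points of $Y_j$ as $(r,e;x_j,x_{j+1},\ldots)_j$, with
$r\in\Z/4n_j\Z$ and $e\in\Z/2n_j\Z$. Put $Y=\bigsqcup_{j\ge1}Y_j$.

The parameter space $\Par$ is the set of pairs $(t,\omega)$, where $t$ is a
$2$-adic integer and $\omega=\omega_0\omega_1\ldots$ is a binary sequence. The
\emph{phase} of the $j$th level is
\[\theta_j=\theta_j(t)=t+jn_j/2\in\Z/2n_j\Z.\]
By Lemma~\ref{lem:sequence}(2), the letter $a_i\in X_j$ is well defined for
$i\in\Z/2n_j\Z$.

\subsection{The generators}

We first define five permutations of $Y\times\Par$ that do not change the
parameter. On $Y_j$, each of the first four changes one coordinate:
\[\alpha\colon r\mapsto r+1,\qquad\beta\colon e\mapsto e+1,\qquad
\xi\colon x_j\mapsto x_j+a_{\theta_j},\qquad
\eta\colon x_j\mapsto x_j+a_{\theta_j+1}.\]
The fifth is the involution $u$ that exchanges
\[(0,0;z_j,x_{j+1},x_{j+2},\ldots)_j\longleftrightarrow
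(2n_{j+1},0;x_{j+1},x_{j+2},\ldots)_{j+1}\]
for all $j\ge1$, and fixes the other points. We regard them as permutations of
$X\times\Par$, acting trivially on the coordinate in $[5]$ and outside the
sets $W_j\times\Par$. In terms of $X$, the above exchange alters only the
letters $x_{j-1}$ and $x_j$, and the letter $x_j$ is far on both sides. Put
$K_0=\langle\alpha,\beta,\xi,\eta,u\rangle$.

For $Z\subset Y\times\Par$ and $\rho\in\Alt(5)$, let $c(Z,\rho)$ be the
permutation of $X\times\Par$ that applies $\rho$ to the first coordinate of
$[5]\times Z$ and fixes all other points. We will use five sets $Z$. To define
them, put for $0\le r\le2n_j$ and $i\in\Z/2n_j\Z$
\[B_j(r,i)=\{z_j+l_1a_{i-1}+\cdots+l_ra_{i-r}\;:\;0\le l_1,\ldots,l_r<N\}
\subset X_j.\]
Then
\begin{equation}
\label{eq:ends}
B_j(0,i)=\{z_j\},\qquad B_j(2n_j,i)=X_j,
\end{equation}
by Lemma~\ref{lem:sequence}(3), and for $r<2n_j$ we have
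\begin{equation}
\label{eq:spread}
B_j(r,i-1)\subset B_j(r+1,i)=
\bigcup_{l=0}^{N-1}\bigl(B_j(r,i-1)+la_{i-1}\bigr).
\end{equation}
Number the pairs $(j,r)$ with $0\le r\le2n_j$ by
$k(j,r)=\sum_{i<j}(2n_i+1)+2n_j-r$, so that
\begin{equation}
\label{eq:numbering}
\begin{gathered}
k(1,2n_1)=0,\qquad k(j,r)=k(j,r+1)+1,\\
k(j+1,2n_{j+1})=k(j,0)+1.
\end{gathered}
\end{equation}

The five subsets of $Y\times\Par$ are given by the following conditions on a
point $(r,e;x_j,\ldots)_j$ and a parameter $(t,\omega)$:
\begin{align*}
I&:\quad r=0;\\
O&:\quad r=2n_j;\\
O_1&:\quad j=1,\quad r=2n_1,\quad e=0;\\
M&:\quad 0\le r\le2n_j,\quad x_j\in B_j(r,\theta_j+e);\\
D&:\quad 0\le r\le2n_j,\quad e=0,\quad x_j\in B_j(r,\theta_j),\quad
\omega_{k(j,r)}=1.
\end{align*}
One can think of $D$ as a conveyor carrying the sequence $\omega$. A bit enters
the $j$th level at $r=0$, where it occupies the single letter $z_j$, and
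leaves at $r=2n_j$, where it occupies all of $X_j$.

Let $S_1$ consist of $\alpha^{\pm1},\beta^{\pm1},\xi^{\pm1},\eta^{\pm1},u$ and
of all $c(Z,\rho)$ with $Z\in\{I,O,O_1,M,D\}$ and $\rho\in\Alt(5)$. On $W_j$
each of these permutations reads and changes only the letters $x_0,\ldots,x_j$,
and depends only on $t$ modulo $2n_j$ and on the bits $\omega_{k(j,r)}$. It
changes the level $j$ by at most one. Hence $S_1$ consists of directed
families.

Let $A=\Alt(X_0)$ act on the letter $x_0$. This is a finite simple group of
finitary families, and it contains the elements $c(O_1,\rho)$.

\begin{defi}
Put $K=\langle S_1\rangle$ and $\Gamma=\langle A,K\rangle$. The group $G$ is
the normal closure of $A$ in $\Gamma$.
\end{defi}

\subsection{Finite generation}

Elements of $K$ move only points with $x_0\in U_1$. So the next lemma shows
that $G$ is finitely generated.

\begin{lemma}
\label{lem:fingen}
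Let $A$ act on the first coordinate of a set $X_0\times\Omega$, and let $L$ be
a finitely generated group of permutations supported in $U_1\times\Omega$.
Then the normal closure of $A$ in $\langle A,L\rangle$ is finitely generated
and contains $[L,L]$.
\end{lemma}

\begin{proof}
For $g\in L$, let $g_i$ be the copy of $g$ acting on $U_i\times\Omega$, so
that $g_1=g$. The even permutations of the five copies $U_i$ belong to $A$.
Hence $g_1g_2^{-1}$ is a commutator of $g$ with an element of $A$, and all
$g_ig_j^{-1}$ with $i\ne j$ are conjugate under $A$. In particular, the normal
closure contains $[g_1g_2^{-1},f_1f_3^{-1}]=[g,f]$ for all $g,f\in L$.

Let $\Sigma$ be a finite symmetric generating set of $L$. Let $H$ be generated
by the $3$-cycles of $A$ and the elements $f_1f_2^{-1}$, $f\in\Sigma$. It
contains $A$ and lies in the normal closure, so it is enough to show that
every $g\in\Sigma$ normalizes $H$. Each of the listed generators of $H$ acts
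trivially on $U_i\times\Omega$ for some $i\ne1$, and so commutes with $g_i$.
Its conjugate by $g$ is then equal to its conjugate by $g_1g_i^{-1}\in H$.
\end{proof}

\subsection{Change of generators}

For $b\in\{0,1\}$ define $\pi_b\colon\Par\to\Par$ by
$\pi_b(t,\omega)=(t-1,b\omega)$. The formula
\[\psi_b(g)_p=g_{\pi_b(p)}\]
defines an endomorphism $\psi_b$ of the group of all families. Since
$\Par=\pi_0(\Par)\sqcup\pi_1(\Par)$, the kernels of $\psi_0$ and $\psi_1$
intersect trivially. Both endomorphisms fix $A$ pointwise.

\begin{proposition}
\label{pr:change}
We have $\psi_b(K)=K$, and hence $\psi_b(\Gamma)=\Gamma$, for $b=0,1$.
\end{proposition}

\begin{proof}
The elements $\alpha,\beta,u$ and the sets $I,O,O_1$ do not depend on the
parameter. The element $\xi'=\psi_b(\xi)$ adds $a_{\theta_j-1}$ to $x_j$. Thus
$\xi'=\xi^N\eta^{-1}$ and $\psi_b(\eta)=\xi$, which shows that
$\psi_b(K_0)=K_0$.

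Let $L$ be either of the groups $K$, $\psi_b(K)$. Call a set
$Z\subset Y\times\Par$ \emph{available in $L$} if $c(Z,\rho)\in L$ for all
$\rho\in\Alt(5)$. Since $\Alt(5)$ is perfect and
\begin{equation}
\label{eq:commutator}
[c(Z,\rho),c(Z',\rho')]=c(Z\cap Z',[\rho,\rho']),
\end{equation}
the available sets are closed under intersections. They are then also closed
under differences and finite unions. As $K_0\le L$, they are permuted
by $K_0$.

Let $M'$ and $D'$ be the sets obtained from $M$ and $D$ by replacing
$(t,\omega)$ by $(t-1,b\omega)$ in their definitions. The group $\psi_b(K)$ is
generated by $K_0$ and the elements $c(Z,\rho)$ for $Z\in\{I,O,O_1,M',D'\}$.
It is therefore enough to express $M',D'$ through $I,O,O_1,M,D$ by the above
operations, and $M,D$ through $I,O,O_1,M',D'$. Clearly $M'=\beta M$. We claim
that
\begin{align}
D&=\bigcup_{l=0}^{N-1}\alpha(\xi')^l(D'\setminus O)\ \cup\
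u\bigl((D'\cap O)\setminus O_1\bigr),\label{eq:forward}\\
D'&=\bigl(M'\cap\alpha^{-1}(D\setminus I)\bigr)\ \cup\ u(D\cap I)\ \cup\ Z_b,
\label{eq:backward}
\end{align}
where $Z_0=\varnothing$ and $Z_1=O_1$.

Fix $(t,\omega)$. For $0\le r\le2n_j$, call the set of points
$(r,0;x_j,\ldots)_j$ the \emph{row} $(j,r)$. All terms of the two unions lie
in the union of the rows. We compare them row by row,
using~\eqref{eq:numbering}.

Let $r<2n_j$. The row $(j,r+1)$ of $D$ and the row $(j,r)$ of $D'$ are governed
by the same bit $\omega_{k(j,r+1)}=(b\omega)_{k(j,r)}$. If it is $0$, both are
empty. If it is $1$, they are given by $x_j\in B_j(r+1,\theta_j)$ and
$x_j\in B_j(r,\theta_j-1)$, respectively, and the latter condition also
describes the row $(j,r)$ of $M'$. By~\eqref{eq:spread}, the first terms
of~\eqref{eq:forward} and~\eqref{eq:backward} give exactly these rows.

The row $(j,0)$ of $D$ and the row $(j+1,2n_{j+1})$ of $D'$ are governed by
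the same bit $\omega_{k(j,0)}$. If it is $1$, then by~\eqref{eq:ends} the
former is given by $x_j=z_j$ and the latter is the whole row, so $u$ exchanges
them. This accounts for the second terms.

The only row left is the row $(1,2n_1)$ of $D'$. It is governed by the bit
$b$, and is equal to $Z_b$. This proves the claim and the proposition.
\end{proof}

\begin{proposition}
\label{pr:square}
The map $\psi=(\psi_0,\psi_1)$ is an isomorphism $G\to G\times G$.
\end{proposition}

\begin{proof}
Each $\psi_b$ maps $\Gamma$ onto $\Gamma$ and fixes $A$, so $\psi_b(G)=G$. We
have already seen that $\psi$ is injective.

Choose non-commuting $\rho,\rho'\in\Alt(5)$, and put
$g=[c(D,\rho),c(O_1,\rho')]$. This element belongs to $G$, because
$c(O_1,\rho')\in A$. The set $D\cap O_1$ is the part of $O_1$ where
$\omega_0=1$. By~\eqref{eq:commutator}, we get $\psi(g)=(1,a)$, where
$a=c(O_1,[\rho,\rho'])$ is a non-trivial element of $A$.

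As $A$ is simple, the normal closure of $a$ in $\Gamma$ is $G$. Since
$\psi_1(\Gamma)=\Gamma$, the images under $\psi$ of the $\Gamma$-conjugates of
$g$ generate $1\times G$. Together with $\psi_0(G)=G$, this gives
$\psi(G)=G\times G$.
\end{proof}

\subsection{Amenability}

We now check the two conditions of Theorem~\ref{th:families} for $S_0=A$ and
the set $S_1$ defined above.

\begin{proposition}
\label{pr:K}
The group $K$ is amenable.
\end{proposition}

\begin{proof}
The group $K$ lies in $\Alt(5)^{Y\times\Par}\rtimes K_0$. By
Lemma~\ref{lem:product}, it is enough to consider $K_0$. The group
$T=\langle\alpha,\beta,\xi,\eta\rangle$ is abelian and maps onto the quotient
of $K_0$ by the normal closure of $u$. This normal closure is generated by the
$T$-conjugates of $u$. So we have to show that
$L=\langle vuv^{-1}:v\in\Sigma\rangle$ is amenable for every finite set
$\Sigma\subset T$.

Write the elements of $\Sigma$ as products of powers of
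$\alpha,\beta,\xi,\eta$, and let $d$ bound the absolute values of the
exponents of $\alpha$. Choose $j_0\ge2$ with $n_{j_0}>d$. For $j\ge j_0$, let
$Y_j^-$ be the part of $Y_j$ where $r\in\{-d,\ldots,d\}$, and let $Y_j^+$ be
its complement in $Y_j$. Every $v\in\Sigma$ maps the points of $Y_j$ with $r=0$
into $Y_j^-$, and those with $r=2n_j$ into $Y_j^+$. It follows that $L$
preserves each of the sets
\[C_{j_0-1}=Y_1\sqcup\cdots\sqcup Y_{j_0-1}\sqcup Y_{j_0}^+,\qquad
C_j=Y_j^-\sqcup Y_{j+1}^+\quad(j\ge j_0),\]
which partition $Y$.

We can write $C_j=F_j\times X_{j+1}\times X_{j+2}\times\cdots$ with $F_j$
finite. For a fixed parameter, $vuv^{-1}$ permutes $F_j$, adds to $x_{j+1}$ a
constant depending only on the point of $F_j$, and does not change the later
letters. Thus $L$ acts on $C_j$ through a subgroup of the wreath product
$X_{j+1}^{F_j}\rtimes\Sym(F_j)$, whose base is abelian.

For $j\ge j_0$ each $vuv^{-1}$ induces a single transposition of $F_j$, so the
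image of $L$ in $\Sym(F_j)$ has order at most $(2|\Sigma|)!$. For $j=j_0-1$
the order is at most $|F_{j_0-1}|!$. These bounds do not depend on the
parameter, so $L$ is amenable by Lemma~\ref{lem:product}.
\end{proof}

\begin{proposition}
\label{pr:capacity}
Condition \textup{(2)} of Theorem~\ref{th:families} holds.
\end{proposition}

\begin{proof}
Fix a block of indices $j\in\{4m-3,\ldots,4m\}$, and let $n=2^{m+1}$ be the
common value of $n_j$ on it. Partition $\Par$ according to $t$ modulo $2n$ and
the bits $\omega_{k(i,r)}$ with $i\le4m$. The number of these bits is
$\sum_{i\le4m}(2n_i+1)\le24n$, so there are at most $2n\cdot2^{24n}$ pieces.

Consider one piece. On it the four phases of the block are constant, and equal
in some order to $t$, $t+n/2$, $t+n$, $t+3n/2$ modulo $2n$. Choose $j$ in the
block such that $\theta_j$ is represented by an integer in $[-n/4,n/4)$. By
Lemma~\ref{lem:sequence}(1), the elements $\xi$ and $\eta$ move the letter
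$x_j$ of a point of $W_j$ by at most $N^{n/4}$. Assign to the piece the
function
\[h(x)=\begin{cases}
\max\{0,\,1-4|x_j|/q_j\}&\text{if $x_i=0$ for all $i>j$,}\\
0&\text{otherwise.}
\end{cases}\]
It is finitely supported, $h(o)=1$, and $h$ vanishes on every sequence that
has a far letter in a position $\ge j$. In particular, $\supp h$ does not meet
$W_i$ for $i>j$. On $W_1,\ldots,W_j$ the generators depend only on the data
defining the piece, so~\eqref{eq:constant} holds.

Suppose that a generator $s$ moves a point $x\in V$. By the definition of the
generators, one of the following cases occurs.
\begin{enumerate}
\item[(a)] Only letters in positions $<j$ change. This happens for $s\in A$,
for $\alpha^{\pm1}$, $\beta^{\pm1}$, $c(Z,\rho)$ on $W_i$ with $i\le j$, for
$\xi^{\pm1},\eta^{\pm1}$ on $W_i$ with $i<j$, and for the exchange by $u$
between $W_i$ and $W_{i+1}$ with $i<j$.
\item[(b)] Both $x$ and its image have a far letter in a position $\ge j$.
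This happens for the elements of $S_1\setminus\{u\}$ on $W_i$ with $i>j$, and
for the exchange by $u$ between $W_i$ and $W_{i+1}$ with $i\ge j$.
\item[(c)] We have $s\in\{\xi^{\pm1},\eta^{\pm1}\}$ and $x\in W_j$.
\end{enumerate}
In the first two cases the value of $h$ does not change. In the third case it
can change only if $x_i=0$ for all $i>j$. There are $|J_j|q_j=40n^2q_j$ such
points in $W_j$, and the change is at most $4N^{n/4}/q_j$. The contribution of
the piece to the sum~\eqref{eq:energy} is therefore at most
\[4\cdot40n^2q_j\cdot\frac{16N^{n/2}}{q_j^2}=\frac{2560\,n^2N^{n/2}}{q_j}.\]
Since $n\ge4$, we have $q_j\ge(N-1)^{n-1}\ge(N/2)^{3n/4}$, and so
$N^{n/2}/q_j\le2^nN^{-n/4}=2^{-29n}$. Summing over all pieces, we bound the
left-hand side of~\eqref{eq:energy} by $5120\,n^32^{-5n}$. This tends to zero
as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:families} and Propositions~\ref{pr:K}
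and~\ref{pr:capacity}, the group $\Gamma$ is amenable, hence so is its
subgroup $G$. The group $G$ contains $A$, is finitely generated by
Lemma~\ref{lem:fingen}, and is isomorphic to $G\times G$ by
Proposition~\ref{pr:square}.
\end{proof}

\section{Examples with prescribed subgroups}
\label{s:embedding}

The following lemma is a form of the classical embedding method of
B.~H.~Neumann and H.~Neumann~\cite{neumanns} and P.~Hall~\cite{hall}. We
include the proof to keep track of amenability.

\begin{lemma}
\label{lem:hall}
Every countable amenable group $H$ embeds into $[Q,Q]$ for some finitely
generated amenable group $Q$.
\end{lemma}

\begin{proof}
Let $H_1\le H^{\Z}\rtimes\Z$ be generated by the shift and by the functions
that are constant on $[0,\infty)$ and trivial elsewhere. It is countable. It
is amenable, because the functions $\Z\to H$ with finitely many values form a
directed union of finite powers of $H$. Every function supported at $0$ is a
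commutator of one of the generating functions with the shift, so $H$ embeds
into $[H_1,H_1]$.

Enumerate $H_1=\{h_1,h_2,\ldots\}$. Define $f\colon\Z\to H_1$ by $f(2^i)=h_i$
for $i\ge1$, and $f=1$ elsewhere. Let $Q\le H_1^{\Z}\rtimes\Z$ be generated by
$f$ and the shift. The supports of two different translates of $f$ have at
most one common point. Hence the quotient of $Q$ by its normal subgroup of
finitely supported functions is metabelian, and $Q$ is amenable. For $i\ne j$,
the function supported at $0$ with value $[h_i,h_j]$ is a commutator of two
translates of $f$. So $[H_1,H_1]$ embeds into $[Q,Q]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:embedding}]
Let $H$ be a countable amenable group, and take $Q$ as in
Lemma~\ref{lem:hall}. Let $\Gamma$ act on $X\times\Par\times Q$, trivially on
the last coordinate. Let $Q$ act by left multiplication on the last coordinate
of the points with $x_0\in U_1$, and trivially on the other points. Put
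$\widetilde\Gamma=\langle\Gamma,Q\rangle$, and let $\widetilde G$ be the
normal closure of $A$ in $\widetilde\Gamma$.

The group $\widetilde\Gamma$ lies in $C(X\times\Par,Q)\rtimes\Gamma$, where
$C(X\times\Par,Q)$ is the group of locally constant maps to $Q$. The latter is
a directed union of finite powers of $Q$. Hence $\widetilde\Gamma$ and
$\widetilde G$ are amenable. By Lemma~\ref{lem:fingen}, applied to
$L=\langle K,Q\rangle$, the group $\widetilde G$ is finitely generated and
contains $[Q,Q]$, and with it a copy of $H$.

An element $g\in\widetilde\Gamma$ is a collection $(g_p)_{p\in\Par}$ of
permutations of $X\times Q$, so we can again put $\psi_b(g)_p=g_{\pi_b(p)}$.
These homomorphisms fix $Q$ pointwise, hence map $\widetilde\Gamma$ onto
itself by Proposition~\ref{pr:change}, and their kernels intersect trivially.
The proof of Proposition~\ref{pr:square} now applies without change and gives
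$\widetilde G\cong\widetilde G\times\widetilde G$.

Finally, there are continuum many isomorphism classes of finitely generated
amenable groups~\cite{grigorchuk}, while a countable group has only countably
many finitely generated subgroups. So the groups $\widetilde G$ fall into
continuum many isomorphism classes.
\end{proof}

\end{document}
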